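\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}

\newcommand{\up}{\upharpoonright}
\newcommand{\ra}{\rightarrow}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathscr}
\newcommand{\MA}{\mathrm{MA}_{\omega_1}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\pos}{\operatorname{pos}}

\begin{document}

\title{MA$_{\omega_1}$ is a Ramsey statement about triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that MA$_{\omega_1}$ is equivalent to $\mathcal{K}_3$, the statement that every c.c.c. partition of $[\omega_1]^3$ has an uncountable 0-homogeneous set. So Todorcevic's hierarchy of partition axioms $\mathcal{K}_n$ collapses at $n=3$, and $\mathcal{K}_3$ implies that the countable chain condition is productive. By a theorem of Peng, triples cannot be replaced by pairs.
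\end{abstract}

\maketitle

\section{Introduction}

Martin's axiom grew out of Solovay and Tennenbaum's consistency proof for Suslin's hypothesis \cite{ST}. Its first nontrivial instance, $\MA$, reads as follows.
\begin{itemize}
\item Any $\omega_1$ dense subsets of a c.c.c. poset are met by a single filter.
\end{itemize}
Todorcevic and Velickovic discovered that the dense sets can be removed from this statement. Recall that a subset of a poset is \emph{centered} (\emph{$n$-linked}) if any finitely many (any $n$) of its elements have a common lower bound.

\begin{thm}[\cite{TV}]\label{tv}
$\MA$ holds iff every uncountable c.c.c. poset has an uncountable centered subset.
\end{thm}

This turns $\MA$ into a Ramsey statement about partitions of $[\omega_1]^{<\omega}$, and raises the problem of whether a fixed finite dimension is enough. Two hierarchies have been used to make the problem precise. Say that a partition $[\omega_1]^n=K_0\cup K_1$ is \emph{c.c.c.} if among any uncountably many finite 0-homogeneous sets there are two with 0-homogeneous union.
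\begin{itemize}
\item (\cite{TV}) $\ms{K}_n$: every uncountable subset of a c.c.c. poset has an uncountable $n$-linked subset.
\item (\cite{T89}, \cite{LT02}) $\mc{K}_n$: every c.c.c. partition of $[\omega_1]^n$ has an uncountable 0-homogeneous set.
\end{itemize}
We have $\MA\Rightarrow\ms{K}_n\Rightarrow\mc{K}_n$. The axiom $\ms{K}_n$ is $n$-dimensional only in its conclusion, since it applies to arbitrary c.c.c. posets. In $\mc{K}_n$ the hypothesis is $n$-dimensional as well. The difference between the two is exactly the productivity of the c.c.c.: $\ms{K}_n$ holds iff $\mc{K}_n$ holds and the product of any two c.c.c. posets is c.c.c. (see \cite[p.~837]{T91} and \cite[Section 1.3]{P25}).

Many consequences of $\MA$ have been derived from these axioms (see \cite{TV}, \cite{T89}, \cite{MY}), and there have been several attempts to separate them from $\MA$. Larson and Todorcevic \cite{LT02} proposed to use extensions by a Suslin tree $S$, and Peng and Wu \cite{PW22} showed that the resulting theory $\MA(S)[S]$ does not prove $\mc{K}_2$. The closest earlier work is the paper \cite{P25} of Peng, which contains the following two results.
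\begin{itemize}
\item $\ms{K}_3$ implies $\MA$.
\item $\mc{K}_2$ does not imply $\mc{K}_3$, and it does not imply that the c.c.c. is productive.
\end{itemize}
The first result does not transfer to $\mc{K}_3$ in the obvious way. If the triples from a c.c.c. poset are colored according to whether they have a lower bound, then the natural proof that this partition is c.c.c. uses all finite powers of the poset, and Martin's axiom for posets whose finite powers are c.c.c. is strictly weaker than the full axiom \cite{P24}. The second result shows that for pairs this obstacle cannot be overcome. What is left of the problem is the following (see \cite{MY} and \cite[Section 1.3]{P25}).

\begin{question}\label{q1}
Let $n\geq 3$. Does $\mc{K}_n$ imply $\MA$? Does it imply $\ms{K}_n$, or $\mc{K}_{n+1}$?
\end{question}

We show that dimension three is enough.

\begin{thm}\label{main}
$\mc{K}_3$ is equivalent to $\MA$.
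\end{thm}

There are two conventions for sets with fewer than $n$ elements. Under the first, all of them count as 0-homogeneous. Under the second, used in \cite{P25}, such a set counts only if it is contained in a member of $K_0$, and $K_0$ is required to be uncountable. The second convention admits more c.c.c. partitions, so it gives the formally stronger axiom. We prove Theorem \ref{main} under the first convention, and hence it holds under both. Under the second convention $\mc{K}_{n+1}$ implies $\mc{K}_n$: give an $(n+1)$-element set color 0 when it is 0-homogeneous. So every part of Question \ref{q1} has a positive answer.

\begin{cor}\label{cor}
With the convention of \cite{P25}, $\mc{K}_n$, $\ms{K}_n$ and $\MA$ are equivalent for every $n\geq 3$. In particular, $\mc{K}_3$ implies that the c.c.c. is productive.
\end{cor}

Together with Peng's model of $\mc{K}_2+\neg\mc{K}_3$, this determines all implications among $\MA$ and the axioms $\mc{K}_n$. Our proof does not use the results of \cite{P25}. Apart from textbook facts, it needs only Theorem \ref{tv} and one of Todorcevic's subadditive functions on $[\omega_1]^2$.

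Peng's model satisfies $\MA$ for posets with property (K). We do not know whether this is unavoidable.

\begin{question}
Does $\mc{K}_2$ imply $\MA$ for posets with property $\mathrm{(K)}$?
\end{question}

Section 2 collects notation and facts about finite closures of countable ordinals. In Section 3 we attach finite sets to pairs of countable ordinals and prove the main combinatorial lemma. In Section 4 we find a c.c.c. poset adding an uncountable set whose finite pieces can be read off from its pairs, and we deduce Theorem \ref{main}.

\section{Preliminaries}

For a finite set of ordinals $a$, we list $a$ increasingly as $a(0),\dots,a(|a|-1)$ and put $a[I]=\{a(s): s\in I\}$. We write $a<b$ if every element of $a$ is below every element of $b$. A sequence $\langle a_\nu:\nu\in\Gamma\rangle$ of finite sets, indexed by a set of ordinals, is an \emph{increasing $\Delta$-system} with root $R$ if $R\subsetneq a_\nu$ for all $\nu$ and $R<a_\nu\setminus R<a_\mu\setminus R$ for $\nu<\mu$. Every uncountable subset of $[\omega_1]^{<\omega}$ contains an uncountable increasing $\Delta$-system.

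\begin{fact}\label{ccc}
A c.c.c. poset preserves stationary subsets of $\omega_1$. If $\langle p_\nu:\nu<\omega_1\rangle$ is a sequence of its conditions, then some condition forces that $p_\nu$ is in the generic filter for uncountably many $\nu$.
\end{fact}

Let $\mc{S}\subseteq[\omega_1]^{<\omega}$ be closed under subsets. A set $Z$ is \emph{$\mc{S}$-homogeneous} if $[Z]^{<\omega}\subseteq\mc{S}$. The next fact is the compactness of $m^Z$.

\begin{fact}\label{compact}
If $m<\omega$ and every finite subset of $Z$ is a union of $m$ members of $\mc{S}$, then $Z$ is a union of $m$ $\mc{S}$-homogeneous sets.
\end{fact}

By \cite[Section 3.2]{T07}, there is a function $e:[\omega_1]^2\ra\omega$ such that $e(\cdot,\beta)$ is one-to-one on $\beta$ for each $\beta$, and for $\alpha<\beta<\gamma$,
$$e(\alpha,\gamma)\leq\max\{e(\alpha,\beta),e(\beta,\gamma)\}\quad\text{and}\quad e(\alpha,\beta)\leq\max\{e(\alpha,\gamma),e(\beta,\gamma)\}.$$
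We fix such an $e$ and set $e(\beta,\beta)=0$. We also fix distinct reals $r_\xi\in 2^\omega$ for $\xi<\omega_1$.

\begin{defn}
Let $k<\omega$ and $\beta<\omega_1$.
\begin{enumerate}
\item $\cl_k(\beta)=\{\xi\leq\beta: e(\xi,\beta)\leq k\}$ and $\pos_k(\beta)=|\cl_k(\beta)|-1$. For a set $X$ of countable ordinals, $\cl_k(X)=\bigcup_{\xi\in X}\cl_k(\xi)$.
\item The \emph{$k$-type} of $\beta$, denoted by $\tp_k(\beta)$, consists of the number $|b|$ and the sequences $\langle e(b(s),b(s')): s<s'<|b|\rangle$ and $\langle r_{b(s)}\up k: s<|b|\rangle$, where $b=\cl_k(\beta)$.
\end{enumerate}
\end{defn}

Since $e(\cdot,\beta)$ is one-to-one, $|\cl_k(\beta)|\leq k+2$. The two inequalities for $e$ give the following.

\begin{fact}\label{closure}
Suppose that $\xi\in\cl_k(\beta)$.
\begin{enumerate}[(a)]
\item $\cl_n(\xi)=\cl_n(\beta)\cap(\xi+1)$ for every $n\geq k$.
\item If $u<\xi$ and $u\notin\cl_k(\beta)$, then $e(u,\xi)=e(u,\beta)>k$.
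\end{enumerate}
\end{fact}

We will use three consequences of (a) without mention. First, $e$ is bounded by $k$ on pairs from $\cl_k(\beta)$. Second, $\cl_n(\cl_k(X))=\cl_n(X)$ for $k\leq n$. Third, the position of $\xi$ in the increasing enumeration of $\cl_k(\beta)$ is $\pos_k(\xi)$, and so it does not depend on $\beta$. The next fact also follows from (a).

\begin{fact}\label{types}
Suppose that $\tp_n(\alpha)=\tp_n(\beta)$ and $\pi:\cl_n(\alpha)\ra\cl_n(\beta)$ is the increasing bijection. Then for $\xi\in\cl_n(\alpha)$ and $k\leq n$,
$$r_\xi\up n=r_{\pi(\xi)}\up n,\quad \pi[\cl_k(\xi)]=\cl_k(\pi(\xi))\quad\text{and}\quad\tp_k(\xi)=\tp_k(\pi(\xi)).$$
\end{fact}

\begin{defn}
Let $a\in[\omega_1]^{<\omega}$ have at least two elements. The \emph{leading pair} of $a$ is $(u,v)$, where $v=\max a$ and $u$ is the element of $a\cap v$ for which $e(u,v)$ is largest.
\end{defn}

If $(u,v)$ is the leading pair of $a$, then $a\subseteq\cl_{e(u,v)}(v)$, and $(u,v)$ is also the leading pair of every subset of $a$ containing $u$ and $v$.

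\begin{lem}\label{leading}
Every uncountable $\mc{A}\subseteq[\omega_1]^{<\omega}$ contains an increasing $\Delta$-system $\langle a_\nu:\nu<\omega_1\rangle$, with root $W$, with the following property. If $\nu<\mu$ and $T\in[a_\nu\cup a_\mu]^3$ is contained in neither $a_\nu$ nor $a_\mu$, then the leading pair of $T$ belongs to $(a_\nu\setminus W)\times(a_\mu\setminus W)$.
\end{lem}
\begin{proof}
Choose an increasing $\Delta$-system and $n<\omega$ such that $e$ is bounded by $n$ on each $[a_\nu]^2$ and the sets $\cl_n(a_\nu)$ form a $\Delta$-system, with root $W'$ say. After discarding finitely many $\nu$, every $a_\nu\setminus W$ is disjoint from $W'$. So $e(u,v)>n$ whenever $\nu<\mu$, $u\in a_\nu\setminus W$ and $v\in a_\mu\setminus W$. A triple $T$ as in the statement meets both $a_\nu\setminus W$ and $a_\mu\setminus W$, and the conclusion follows.
\end{proof}

\section{Describing sets by pairs}

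In this section and the next, $\mc{P}$ is an uncountable c.c.c. poset with no uncountable centered subset. Our aim is to produce a c.c.c. partition of triples with no uncountable 0-homogeneous set.

If a c.c.c. poset adds a set $Y\subseteq\omega_1$, then the finite sets that can be forced into $Y$ form a c.c.c. family. Membership in this family is usually not decided by triples. Suppose, however, that for $u<v$ in $Y$ the finite set $Y\cap\cl_{e(u,v)}(v)$ is always computed from $(u,v)$ by a function $N$ in the ground model. Then a finite set $a$ with leading pair $(u,v)$ can be forced into $Y$ iff $\{u,v\}$ can be forced into $Y$ and $a\subseteq N(u,v)$. This is a statement about triples. We obtain a set $Y$ of nearly this kind in three steps.
\begin{enumerate}[($\bigstar$1)]
\item We define functions $N_i$ and families $\mc{S}_i\subseteq[\omega_1]^{<\omega}$ for $i<\omega$. The poset $\mc{P}$ ensures that no uncountable set is $\mc{S}_i$-homogeneous.
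\item We show that, as long as there is no uncountable $\mc{S}_i$-homogeneous set for any $i$, the functions $N_i$ take the values needed to amalgamate finite approximations to $Y$.
\item If some c.c.c. poset adds an uncountable $\mc{S}_i$-homogeneous set, then it also adds a suitable $Y$. If none does, then by ($\bigstar$2) the poset of finite approximations is c.c.c., and it adds such a set after all.
\end{enumerate}

\medskip
Take distinct $p_\alpha\in\mc{P}$ for $\alpha<\omega_1$, and let $p^*$ force that uncountably many of them are in the generic filter. For each $\xi<\omega_1$, the set $\{p_\alpha:\alpha\geq\xi\}$ is predense below $p^*$. By the c.c.c., we can fix
$$\{p_{\xi,j}:j<\omega\}\subseteq\{p_\alpha:\alpha\geq\xi\}$$
that is still predense below $p^*$. If $j<\omega$ and $Z\subseteq\omega_1$ is uncountable, then $\{p_{\xi,j}:\xi\in Z\}$ is uncountable, and therefore not centered.

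\begin{defn}
Let $q\leq p^*$. A finite set $x\subseteq\omega_1$ is a \emph{$q$-cell} if either $|x|\leq 1$ or there is $t\in 2^{<\omega}$ such that
$$t\subseteq r_\xi\ \text{ and }\ q\leq p_{\xi,|t|}\ \text{ for every }\xi\in x.$$
Any such $t$ is called a \emph{witness} for $x$ and $q$.
\end{defn}

The next definition refers to a sequence $\langle N_i:i<\omega\rangle$ of partial functions from $[\omega_1]^2$ to $[\omega_1]^{<\omega}$, which will be chosen in Lemma \ref{recursion}.

\begin{defn}\label{tame}
\begin{enumerate}
\item Let $X\subseteq\omega_1$ and let $u<v$ be in $X$. The pair $(u,v)$ \emph{$i$-describes} $X$ if $N_i(u,v)$ is defined and
$$N_i(u,v)=X\cap\cl_{e(u,v)}(v).$$
\item $X$ is \emph{$i$-described} if for each $v\in X$ there are at most $(i+2)^2$ ordinals $u\in X\cap v$ such that $(u,v)$ does not $i$-describe $X$.
\item A finite set $a\subseteq\omega_1$ is \emph{tame} if there is $q\leq p^*$ such that for every $i<\omega$,
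\begin{itemize}
\item[(T1)] $\cl_i(a)$ is a union of $(i+2)^2$ $q$-cells;
\item[(T2)] $\cl_i(a)$ is $i$-described.
\end{itemize}
\end{enumerate}
\end{defn}

\begin{fact}\label{local}
\begin{enumerate}[(a)]
\item If $|a|\leq i+2$, then {\rm(T1)} and {\rm(T2)} hold at $i$, whatever $q$ and $N_i$ are.
\item If $a\subseteq\cl_k(\beta)$, then the tameness of $a$ depends only on the restrictions of the functions $N_i$ to pairs $(u,v)$ with $e(u,v)\leq k$.
\end{enumerate}
\end{fact}
\begin{proof}
In (a), $|\cl_i(a)|\leq(i+2)^2$. In (b), $|a|\leq k+2$, so only the indices $i\leq k$ matter, and for these $\cl_i(a)\subseteq\cl_k(\beta)$.
\end{proof}

A \emph{label} is a triple $\ell=(k,\sigma,I)$, where $k<\omega$, $\sigma$ is the $k$-type of some $\beta<\omega_1$, and $I\subseteq|\cl_k(\beta)|$. For every $\beta$ with $\tp_k(\beta)=\sigma$, put
$$a_\ell(\beta)=\cl_k(\beta)[I].$$
For each $i\leq k$ there is a set $I_{\ell,i}$, depending only on $\ell$ and $i$, such that
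$$\cl_i(a_\ell(\beta))=\cl_k(\beta)[I_{\ell,i}]\quad\text{whenever }\tp_k(\beta)=\sigma.$$
There are countably many labels. Fix a map $\delta\mapsto\ell_\delta=(k_\delta,\sigma_\delta,I_\delta)$ on $\omega_1$ that takes each label on a stationary set. We abbreviate $a_{\ell_\delta}(\beta)$ to $a_\delta(\beta)$.

The value $N_i(u,v)$ will be read from the label of an ordinal $\delta$ between $u$ and $v$. As in Todorcevic's square-bracket operation (\cite{T87}, \cite[Chapter 5]{T07}), the length of agreement between two reals limits how far we may look for $\delta$. Here several ordinals $\delta$ compete for the same pair, and we choose among them by recursion.

\begin{defn}\label{request}
Let $u<\omega_1$.
\begin{enumerate}
\item A \emph{request for $u$} is a pair $(\delta,\beta)$ such that $u<\delta\leq\beta<\omega_1$, $\tp_{k_\delta}(\beta)=\sigma_\delta$, and some $\hat u\in\cl_{k_\delta}(\beta)\setminus\delta$ satisfies
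$$\tp_n(\hat u)=\tp_n(u)\quad\text{for } n=\max\{k_\delta,e(\delta,\beta)\}.$$
The \emph{level} of the request is $e(u,\beta)$.
\item A request $(\delta',\beta')$ for $u$ \emph{obstructs} a request $(\delta,\beta)$ for $u$ if $\delta'<\delta$ and, for $l=\min\{k_{\delta'},k_\delta\}$, the set
$$\cl_l(a_{\delta'}(\beta'))\cap\cl_l(a_\delta(\beta))$$
has an element $\geq\delta$.
\end{enumerate}
\end{defn}

\begin{lem}\label{level}
If $(\delta,\beta)$ is a request for $u$ of level $m$, then $k_\delta<m$, and $e(u,v)=m$ for every $v\in\cl_{k_\delta}(\beta)\setminus\delta$. Every request for $u$ that obstructs $(\delta,\beta)$ also has level $m$.
\end{lem}
\begin{proof}
Let $k=k_\delta$ and let $\hat u$ be as in Definition \ref{request}. Then $u<\hat u$ and $\pos_k(u)=\pos_k(\hat u)$, so $u\notin\cl_k(\beta)$. The first assertion now follows from Fact \ref{closure}(b). For the second, apply the first to both requests, taking $v$ to be the ordinal that witnesses the obstruction.
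\end{proof}

\begin{lem}\label{recursion}
We can choose the functions $N_i$, and declare some requests for each $u<\omega_1$ to be \emph{accepted for $u$}, in such a way that the following hold.
\begin{enumerate}[(a)]
\item A request $(\delta,\beta)$ for $u$ is accepted for $u$ iff $a_\delta(\beta)$ is tame and no request accepted for $u$ obstructs it.
\item If $(\delta,\beta)$ is accepted for $u$, $i\leq k=k_\delta$ and $v\in\cl_i(a_\delta(\beta))\setminus\delta$, then
$$N_i(u,v)=\{w\in\cl_k(u)\cup\cl_k(v):\pos_k(w)\in I_{\ell_\delta,i}\}.$$
\end{enumerate}
\end{lem}
\begin{proof}
We use recursion on $m<\omega$. At step $m$ we decide which requests of level $m$ are accepted, and we define the functions $N_i$ on the pairs $(u,v)$ with $e(u,v)=m$.

If $(\delta,\beta)$ is a request for $u$ of level $m$, then $k_\delta<m$. So by Fact \ref{local}(b), the earlier steps have already determined whether $a_\delta(\beta)$ is tame. A request that obstructs $(\delta,\beta)$ has level $m$ and a smaller first coordinate. Hence, for each $u$, clause (a) defines acceptance at level $m$ by recursion on $\delta$.

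Now let $e(u,v)=m$. Define $N_i(u,v)$ by the formula in (b) if there is a request as in (b), and leave it undefined otherwise. By Lemma \ref{level}, any such request has level $m$. If $(\delta',\beta')$ and $(\delta,\beta)$ are two such requests and $\delta'<\delta$, then $v$ witnesses that the first obstructs the second, contrary to (a). So $\delta$ is unique. The formula depends only on $\delta$, $i$, $u$ and $v$, so $N_i(u,v)$ is well defined.
\end{proof}

We fix these choices from now on.

\begin{defn}
$\mc{S}_i$ is the family of all $x$ such that $x\subseteq\cl_i(a)$ for some tame $a$.
\end{defn}

\begin{lem}\label{none}
For every $i<\omega$, there is no uncountable $\mc{S}_i$-homogeneous set.
\end{lem}
\begin{proof}
Call $x$ a cell if it is a $q$-cell for some $q\leq p^*$. Subsets of cells are cells. If the lemma fails, then (T1) and Fact \ref{compact} give an uncountable $Z$ all of whose finite subsets are cells. Fix distinct $\xi,\eta\in Z$ and $n$ with $r_\xi\up n\neq r_\eta\up n$. For each $j<n$, choose a finite $x_j\subseteq Z$ such that $\{p_{\zeta,j}:\zeta\in x_j\}$ has no lower bound. The cell $\{\xi,\eta\}\cup\bigcup_{j<n}x_j$ has a witness $t$. Since $t\subseteq r_\xi$ and $t\subseteq r_\eta$, we have $|t|<n$. This contradicts the choice of $x_{|t|}$.
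\end{proof}

The next lemma is step ($\bigstar$2). Whenever we work in a forcing extension, the functions $N_i$, the families $\mc{S}_i$, the tame sets and the accepted requests are those of the ground model.

\begin{lem}\label{key}
Let $\ell=(k,\sigma,I)$ be a label, and work in a c.c.c. forcing extension in which there is no uncountable $\mc{S}_k$-homogeneous set. Suppose that $\Gamma\subseteq\omega_1$ is uncountable and
\begin{enumerate}[(i)]
\item $\tp_k(\beta)=\sigma$ and $a_\ell(\beta)$ is tame for every $\beta\in\Gamma$;
\item $\langle\cl_k(\beta):\beta\in\Gamma\rangle$ is an increasing $\Delta$-system with root $R$.
\end{enumerate}
Then there are $\alpha<\delta\leq\beta$ such that $\alpha,\beta\in\Gamma$, $\ell_\delta=\ell$, $\cl_k(\beta)\cap\delta=R$, and $(\delta,\beta)$ is accepted for every $u\in\cl_k(\alpha)\setminus R$.
\end{lem}
\begin{proof}
We choose $\delta$ first, then a finite set $C$ of possible values of $\beta$, and then $\alpha$.

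Let $M\prec H(\omega_2)$ be countable, with $\Gamma$, $e$ and $\langle r_\xi:\xi<\omega_1\rangle$ in $M$, such that $\delta=M\cap\omega_1$ satisfies $\ell_\delta=\ell$. Since $\Gamma\cap\delta$ is unbounded in $\delta$, (ii) gives $\cl_k(\beta)\cap\delta=R$ for all $\beta\in\Gamma\setminus\delta$. For such $\beta$ put
$$\lambda(\beta)=\min(\cl_k(\beta)\setminus\delta).$$
The function $\lambda$ is one-to-one. Find $j\geq k$ and a $j$-type $\tau$ such that
$$B=\{\beta\in\Gamma\setminus\delta: e(\delta,\beta)\leq j\text{ and }\tp_j(\beta)=\tau\}$$
is uncountable. By Fact \ref{compact} and the assumption on $\mc{S}_k$, there is a finite $C\subseteq B$ such that
\begin{enumerate}
\item $\lambda[C]$ is not a union of $k+2$ members of $\mc{S}_k$.
\end{enumerate}
Choose $c\geq k$ such that
\begin{enumerate}\setcounter{enumi}{1}
\item $e$ is bounded by $c$ on pairs from $\lambda[C]\cup\{\delta\}$,
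\end{enumerate}
and let $D=\cl_c(C)\setminus\delta$. This set is finite.

The set $U=\{\alpha\in\Gamma:\tp_j(\alpha)=\tau\}$ is uncountable and belongs to $M$. In $M$ there is an uncountable $U'\subseteq U$ such that $\{\cl_c(\alpha):\alpha\in U'\}$ is a $\Delta$-system. Its root is contained in $\delta$, so $\cl_c(\alpha)\cap D=\emptyset$ for all but finitely many $\alpha\in U'$. It follows that for some $n\geq c$, uncountably many $\alpha\in U$ satisfy
\begin{enumerate}\setcounter{enumi}{2}
\item $r_\zeta\up n\neq r_\xi\up n$ for all $\zeta\in\cl_c(\alpha)$ and $\xi\in D$.
\end{enumerate}
The set of these $\alpha$ belongs to $M$, because $\{r_\xi\up n:\xi\in D\}$ does. By (ii) and elementarity, we can fix $\alpha\in U\cap\delta$ that satisfies (3) and, with $K=\cl_k(\alpha)\setminus R$,
\begin{enumerate}\setcounter{enumi}{3}
\item $\cl_n(C)\cap\delta<K$.
\end{enumerate}

For $u\in K$ and $\beta\in C$, the pair $(\delta,\beta)$ is a request for $u$. Indeed, $\tp_j(\alpha)=\tp_j(\beta)$ and $j\geq\max\{k,e(\delta,\beta)\}$, so by Fact \ref{types} the element of $\cl_k(\beta)\setminus R$ that corresponds to $u$ serves as $\hat u$. Moreover, $a_\delta(\beta)$ is tame. So this request is accepted for $u$ unless an accepted request obstructs it.

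\medskip
\noindent\textbf{Claim 1.} Let $u\in K$ and $\beta\in C$. If a request $(\delta',\beta')$ for $u$ obstructs $(\delta,\beta)$, then $k_{\delta'}\geq c$.

\begin{proof}[Proof of Claim 1]
Suppose that $k'=k_{\delta'}<c$. The obstruction gives an ordinal $\xi\geq\delta$ in $\cl_{k'}(\beta')\cap\cl_k(\beta)$. Note that $\xi\in D$. By Fact \ref{closure}(a),
$$\cl_n(\beta')\cap(\xi+1)=\cl_n(\xi)=\cl_n(\beta)\cap(\xi+1).$$
Since $u<\delta'<\delta$, (4) shows that $\delta'$ is not in this set. So $e(\delta',\beta')>n$. By the definition of a request and Fact \ref{types}, there is $\hat u\in\cl_{k'}(\beta')\setminus\delta'$ with
$$\tp_n(\hat u)=\tp_n(u).$$

Suppose first that $\hat u\leq\xi$. Then $\hat u\in\cl_{k'}(\xi)\subseteq\cl_c(\beta)$. Since $\hat u>u$, (4) gives $\hat u\geq\delta$, and so $\hat u\in D$. But $u\in\cl_c(\alpha)$ and $r_u\up n=r_{\hat u}\up n$, contrary to (3).

Suppose next that $\hat u>\xi$. Then $\xi\in\cl_{k'}(\hat u)\subseteq\cl_c(\hat u)$. By Fact \ref{types}, there is $\zeta\in\cl_c(u)\subseteq\cl_c(\alpha)$ with $r_\zeta\up n=r_\xi\up n$. Again this contradicts (3).
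\end{proof}

For $u\in K$, let $C_u$ be the set of $\beta\in C$ such that $(\delta,\beta)$ is not accepted for $u$.

\medskip
\noindent\textbf{Claim 2.} $\lambda[C_u]\in\mc{S}_k$ for every $u\in K$.

\begin{proof}[Proof of Claim 2]
We may assume that $C_u\neq\emptyset$. For each $\beta\in C_u$, choose a request $(\delta_\beta,\gamma_\beta)$ that is accepted for $u$ and obstructs $(\delta,\beta)$. The set $b_\beta=a_{\delta_\beta}(\gamma_\beta)$ is tame. By Claim 1, $k_{\delta_\beta}\geq c\geq k$, so $\cl_k(b_\beta)$ contains some $\xi\in\cl_k(\beta)\setminus\delta$. Since $\lambda(\beta)\in\cl_k(\xi)$, and by (2),
\begin{enumerate}\setcounter{enumi}{4}
\item $\lambda(\beta)\in\cl_k(b_\beta)$ and $\delta\in\cl_c(b_\beta)$.
\end{enumerate}

If $\beta,\beta'\in C_u$ and $\delta_{\beta'}<\delta_\beta$, then by (5) and Claim 1 the ordinal $\delta$ witnesses that $(\delta_{\beta'},\gamma_{\beta'})$ obstructs $(\delta_\beta,\gamma_\beta)$. This cannot happen, since both are accepted for $u$. So all the $\delta_\beta$ are equal. Let $\ell'=(k',\sigma',I')$ be their label. Then $\cl_k(b_\beta)=\cl_{k'}(\gamma_\beta)[I_{\ell',k}]$, and (5) gives
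\begin{enumerate}\setcounter{enumi}{5}
\item $\pos_{k'}(\lambda(\beta))\in I_{\ell',k}$ for every $\beta\in C_u$.
\end{enumerate}

Take $\beta^*\in C_u$ with $\lambda(\beta^*)$ largest. By (2), (5) and $c\leq k'$,
$$\lambda[C_u]\subseteq\cl_c(\lambda(\beta^*))\subseteq\cl_{k'}(\gamma_{\beta^*}).$$
Now (6) shows that $\lambda[C_u]\subseteq\cl_{k'}(\gamma_{\beta^*})[I_{\ell',k}]=\cl_k(b_{\beta^*})$.
\end{proof}

Since $|K|\leq k+2$, it follows from (1) and Claim 2 that some $\beta\in C$ lies in no $C_u$. Then $\alpha$, $\delta$ and $\beta$ satisfy the conclusion of the lemma.
\end{proof}

\noindent\textbf{Remark.} The proof of Lemma \ref{key} never uses the meaning of tameness. If we fix $n$ and call a set tame when it has at most $n$ elements, then the hypothesis on $\mc{S}_k$ holds trivially. Take $f:\omega\ra\omega$ assuming each value infinitely often, and give $(u,v)$ the color $f(k_\delta)$ when some $(\delta,\beta)$ is accepted for $u$ and $v\in a_\delta(\beta)\setminus\delta$. The lemma then yields the relation $\mathrm{Pr}_1(\omega_1,\omega,n+1)$, which Peng and Wu \cite{PW18} proved by extending Moore's oscillation method \cite{M06}. We will not need this.

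\section{\texorpdfstring{$\mc{K}_3$}{K3} implies \texorpdfstring{MA$_{\omega_1}$}{MA(omega1)}}

We begin with step ($\bigstar$3). Note that the proof forces with $\mc{P}$ only once, so it needs no information about the powers of $\mc{P}$.

\begin{prop}\label{adding}
For some $i<\omega$, some c.c.c. poset forces that there is an uncountable $\mc{S}_i$-homogeneous set.
\end{prop}
\begin{proof}
Suppose not. Then no c.c.c. forcing extension contains an uncountable $\mc{S}_i$-homogeneous set for any $i$. Let $\mc{Q}$ be the poset of tame sets, ordered by reverse inclusion. By Fact \ref{local}(a), all singletons belong to $\mc{Q}$, and the union of a filter in $\mc{Q}$ is $\mc{S}_0$-homogeneous. So by Fact \ref{ccc}, we reach a contradiction once we show that $\mc{Q}$ is c.c.c.

Let $\mc{A}\subseteq\mc{Q}$ be uncountable. Each nonempty $a\in\mc{A}$ is contained in $\cl_k(\max a)$ for all large $k$. After shrinking $\mc{A}$, we may therefore assume that for some label $\ell=(k,\sigma,I)$ and some uncountable $\Gamma\subseteq\omega_1$,
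\begin{enumerate}
\item $2|I|\leq k$, $\tp_k(\beta)=\sigma$ for $\beta\in\Gamma$, and $\mc{A}=\{a_\ell(\beta):\beta\in\Gamma\}$;
\item $\langle\cl_k(\beta):\beta\in\Gamma\rangle$ is an increasing $\Delta$-system with root $R$.
\end{enumerate}
For $\beta\in\Gamma$, let $q_\beta\leq p^*$ show that $a_\ell(\beta)$ is tame. For $i\leq k$, write $\cl_i(a_\ell(\beta))$ as a union of $q_\beta$-cells $x^\beta_{i,s}$, where $s<(i+2)^2$. Each set $\{p_{\xi,j}:j<\omega\}$ is predense below $p^*$. So, after extending $q_\beta$, the cells with at most one element have witnesses too. Shrinking $\Gamma$ again, we find $t_{i,s}\in 2^{<\omega}$ such that
\begin{enumerate}\setcounter{enumi}{2}
\item $t_{i,s}$ is a witness for $x^\beta_{i,s}$ and $q_\beta$, for all $\beta\in\Gamma$, $i\leq k$ and $s<(i+2)^2$.
\end{enumerate}

Take a generic $G\subseteq\mc{P}$ such that $\{\beta\in\Gamma:q_\beta\in G\}$ is uncountable, and apply Lemma \ref{key} to this set in $V[G]$. We get $\alpha<\delta\leq\beta$ with $\alpha,\beta\in\Gamma$ such that
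\begin{enumerate}\setcounter{enumi}{3}
\item $q_\alpha$ and $q_\beta$ have a common extension $q$;
\item $\ell_\delta=\ell$, $\cl_k(\beta)\cap\delta=R$, and $(\delta,\beta)$ is accepted for every $u\in\cl_k(\alpha)\setminus R$.
\end{enumerate}
Both statements hold in $V$, and we return there. We check that $q$ shows $a=a_\ell(\alpha)\cup a_\ell(\beta)$ to be tame.

Since $|a|\leq k$, it is enough by Fact \ref{local}(a) to consider $i\leq k$. Put
$$X=\cl_i(a_\ell(\alpha))=\cl_k(\alpha)[I_{\ell,i}]\quad\text{and}\quad X'=\cl_i(a_\ell(\beta))=\cl_k(\beta)[I_{\ell,i}].$$
Then $\cl_i(a)=X\cup X'$ and $X\cap R=X'\cap R$. By (3), each $x^\alpha_{i,s}\cup x^\beta_{i,s}$ is a $q$-cell. This proves (T1).

For (T2), consider first $v\in X$. Here $(X\cup X')\cap(v+1)=X\cap(v+1)$, so the requirement at $v$ is inherited from $X$. Now let $v\in X'\setminus R$. If $u\in X'\cap v$, then $e(u,v)\leq k$, so $\cl_{e(u,v)}(v)\subseteq\cl_k(\beta)$. As $(X\cup X')\cap\cl_k(\beta)=X'$, the pair $(u,v)$ $i$-describes $X\cup X'$ iff it $i$-describes $X'$. It remains to show that $(u,v)$ $i$-describes $X\cup X'$ for every $u\in X\setminus R$.

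By (5) and Lemma \ref{recursion}(b),
$$N_i(u,v)=(X\cap(u+1))\cup(X'\cap(v+1)).$$
For $w\in X\setminus R$ we have $e(w,v)>k$ by Fact \ref{closure}(b). So if $w<w'$ are in $X\setminus R$, then
$$e(w,v)\leq\max\{e(w,w'),e(w',v)\}=e(w',v),$$
and the inequality is strict because $e(\cdot,v)$ is one-to-one. Hence the elements of $X\setminus R$ that lie in $\cl_{e(u,v)}(v)$ are exactly those $\leq u$. Also $X'\cap(v+1)$, which includes $X\cap R$, is contained in $\cl_k(v)\subseteq\cl_{e(u,v)}(v)$. Therefore
$$(X\cup X')\cap\cl_{e(u,v)}(v)=N_i(u,v).$$
So $a$ is tame, and $\mc{A}$ is not an antichain.
\end{proof}

\begin{lem}\label{limit}
The following holds in every forcing extension. If $Z$ is $\mc{S}_i$-homogeneous and $i\leq c<\omega$, then there is $Y\supseteq\cl_c(Z)$ that is $c$-described and $\mc{S}_c$-homogeneous.
\end{lem}
\begin{proof}
Let $\mc{Y}$ be the collection of $c$-described $\mc{S}_c$-homogeneous subsets of $\omega_1$. A failure of either property is witnessed by the intersection of the set with a finite set. So $\mc{Y}$ is closed in the compact space $2^{\omega_1}$. By (T2), $\mc{Y}$ contains $\cl_c(a)$ for every tame $a$. If $x\subseteq Z$ is finite, then $x\subseteq\cl_i(a)$ for some tame $a$, and then $\cl_c(x)\subseteq\cl_c(a)$. Thus the closed sets $\{Y\in\mc{Y}:\cl_c(x)\subseteq Y\}$, for $x\in[Z]^{<\omega}$, have the finite intersection property.
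\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $\MA$. The finite 0-homogeneous sets of a c.c.c. partition form an uncountable c.c.c. poset. By Theorem \ref{tv} it has an uncountable centered subset, whose union is an uncountable 0-homogeneous set.

Now assume that $\MA$ fails. By Theorem \ref{tv}, there is a poset $\mc{P}$ as in Section 3. It suffices to find a c.c.c. partition of the triples from some uncountable subset of $\omega_1$ that has no uncountable 0-homogeneous set. All sets with at most two elements count as 0-homogeneous.

By Proposition \ref{adding}, fix $i<\omega$, a c.c.c. poset $\mc{R}$, and an $\mc{R}$-name $\dot Z$ for an uncountable $\mc{S}_i$-homogeneous set. Let $A$ be the set of all $u<\omega_1$ that some condition forces into $\dot Z$. Then $A$ is uncountable. Call distinct $u,v\in A$ \emph{adjacent} if some condition forces $\{u,v\}\subseteq\dot Z$. Since $\mc{R}$ is c.c.c.,
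\begin{enumerate}
\item every uncountable subset of $A$ has two adjacent elements.
\end{enumerate}
Say that two disjoint sets are \emph{joined} if some element of one is adjacent to some element of the other.

\medskip
\noindent\textbf{Case 1.} \emph{Every uncountable pairwise disjoint family of nonempty finite subsets of $A$ has two members that are not joined.}

Put $T\in[A]^3$ into $K_0$ iff the two ordinals in its leading pair are not adjacent. Given uncountably many finite 0-homogeneous sets, choose $\langle a_\nu:\nu<\omega_1\rangle$ and $W$ as in Lemma \ref{leading}. There are $\nu<\mu$ such that $a_\nu\setminus W$ and $a_\mu\setminus W$ are not joined, and then $a_\nu\cup a_\mu$ is 0-homogeneous. So the partition is c.c.c.

Suppose that $H\subseteq A$ is 0-homogeneous and $v\in H$. If $u,w\in H\cap v$ are distinct, then $(u,v)$ or $(w,v)$ is the leading pair of $\{u,w,v\}$. So $v$ is adjacent to at most one element of $H\cap v$. By recursion along $H$, we can split $H$ into two sets, neither of which has adjacent elements. By (1), $H$ is countable.

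\medskip
\noindent\textbf{Case 2.} \emph{There is an uncountable pairwise disjoint family $\mc{B}$ of nonempty finite subsets of $A$, any two of which are joined.}

Shrinking $\mc{B}$, fix $c\geq i$ such that $e$ is bounded by $c$ on $[b]^2$ for all $b\in\mc{B}$. Then $\min b\in\cl_c(u)$ whenever $u\in b\in\mc{B}$. Let
$$A'=\{\min b: b\in\mc{B}\}.$$
By Lemma \ref{limit}, take an $\mc{R}$-name $\dot Y$ for a $c$-described $\mc{S}_c$-homogeneous superset of $\cl_c(\dot Z)$. Call a finite set $a$ \emph{possible} if some condition forces $a\subseteq\dot Y$. Then
\begin{enumerate}\setcounter{enumi}{1}
\item every possible set belongs to $\mc{S}_c$;
\item every subset of $A'$ with at most two elements is possible.
\end{enumerate}
Here (3) holds because any two members of $\mc{B}$ are joined.

Let $T\in[A']^3$ have leading pair $(u,v)$. Put $T$ into $K_0$ iff some condition forces
$$T\subseteq\dot Y\ \text{ and }\ (u,v)\ c\text{-describes }\dot Y.$$
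We claim that
\begin{enumerate}\setcounter{enumi}{3}
\item every finite 0-homogeneous $a\subseteq A'$ is possible.
\end{enumerate}
By (3), we may assume that $|a|\geq 3$. Let $(u,v)$ be the leading pair of $a$. For $w\in a\setminus\{u,v\}$, the triple $\{u,v,w\}$ has the same leading pair and is contained in $\cl_{e(u,v)}(v)$. A condition showing that this triple is in $K_0$ therefore forces
$$\{u,v,w\}\subseteq\dot Y\cap\cl_{e(u,v)}(v)=N_c(u,v).$$
The set $N_c(u,v)$ depends neither on $w$ nor on the condition. So $a\subseteq N_c(u,v)$, and any one of these conditions forces $a\subseteq\dot Y$. This proves (4).

By (2) and (4), every 0-homogeneous set is $\mc{S}_c$-homogeneous. So it is countable, by Lemma \ref{none}.

Finally we check that the partition is c.c.c. Given uncountably many finite 0-homogeneous sets, choose $\langle a_\nu:\nu<\omega_1\rangle$ and $W$ as in Lemma \ref{leading}. By (4) and Fact \ref{ccc}, there is a generic $G\subseteq\mc{R}$ such that, for $Y=\dot Y^G$, the set
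$$\Sigma=\{\nu<\omega_1: a_\nu\subseteq Y\}$$
is uncountable. Pick $\mu\in\Sigma$ with $\Sigma\cap\mu$ infinite. Since $Y$ is $c$-described, each $v\in a_\mu$ has only finitely many $u\in Y\cap v$ for which $(u,v)$ does not $c$-describe $Y$. So there is $\nu\in\Sigma\cap\mu$ such that every pair in $(a_\nu\setminus W)\times(a_\mu\setminus W)$ $c$-describes $Y$.

Let $T\in[a_\nu\cup a_\mu]^3$. If $T$ is contained in $a_\nu$ or in $a_\mu$, then $T\in K_0$. Otherwise, by Lemma \ref{leading}, the leading pair of $T$ $c$-describes $Y$. Also $T\subseteq Y$. Some condition in $G$ forces these two facts, so again $T\in K_0$. Hence $a_\nu\cup a_\mu$ is 0-homogeneous.

\medskip
In both cases $\mc{K}_3$ fails.
\end{proof}

\end{document}
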